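\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\cc{\mathfrak c}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmRes}{Theorem \ref{thm resolvent}}
\newtheorem*{thmTr}{Theorem \ref{thm traces}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Second Eigenvalue of Random Regular Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_2$ be the second largest eigenvalue, in modulus, of a uniformly random $d$-regular digraph on $N$ vertices, with $d\ge2$ fixed. We prove (Theorem \ref{main}) that, with high probability, $|\lambda_2|-\sqrt d$ is positive and of exact order $\sqrt{(\log N)/N}$. In particular, almost no regular digraph is Ramanujan. Along the way we obtain a resolvent bound with exponent $-3/2$ almost down to this scale, and we show that the centred traces of powers grow rapidly beyond the power $\sqrt N$. The main tool is an extension of the partition structure diagrams of Haagerup, Kemp and Speicher to walks on graphs with many cycles.
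\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Main Results}
This paper locates the spectral edge of a random regular directed graph of fixed degree $d\ge2$. A digraph is \emph{$d$-regular} if all of its in-degrees and out-degrees equal $d$. Order the eigenvalues of its adjacency matrix $A$ so that $d=\lambda_1\ge|\lambda_2|\ge\cdots\ge|\lambda_N|$. The spectrum of the $d$-regular directed tree is the disc of radius $\sqrt d$. Accordingly, a connected $d$-regular digraph is called \emph{Ramanujan} if each eigenvalue has modulus $d$ or at most $\sqrt d$; see \cite{Par}.

Coste \cite{Cos} proved the directed Alon conjecture, that $|\lambda_2|\le\sqrt d+o(1)$ for a random $d$-regular digraph. Coste, Lambert and Zhu \cite{CLZ} gave a second proof. The bound $|\lambda_2|\ge\sqrt d-o(1)$ follows from the oriented Kesten--McKay law, recently proved by He and Huang \cite{HH}; see also \cite{BZ} for the directed configuration model and \cite{CZ} for Erd\H{o}s--R\'enyi digraphs. As far as we know, neither the size nor the sign of $|\lambda_2|-\sqrt d$ has been determined. Both questions are settled in neighbouring models. Huang, McKenzie and Yau \cite{HMY} showed that the edge of an undirected random regular graph fluctuates on the scale $N^{-2/3}$, and that about $69\%$ of these graphs are Ramanujan. The spectral radius of a dense matrix with i.i.d.\ complex entries exceeds its limit by order $\sqrt{(\log N)/N}$ (cf.\ \cite{Rid,CEX}).

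Our starting point is the work of Haagerup, Kemp and Speicher \cite{HKS}. The normalized adjacency operator of the directed tree is $a_\infty=d^{-1/2}(u_1+\cdots+u_d)$, with $u_i$ free Haar unitaries. It is $\mathscr R$-diagonal, and their theorem gives
\begin{equation}\label{eq HKS}
\|(\lambda-a_\infty)^{-1}\|\sim\sqrt{\tfrac{27}{32}v}\;(\lambda-1)^{-3/2}\quad(\lambda\downarrow1),
\qquad v=\|a_\infty\|_4^4-1=1-\tfrac1d .
\end{equation}
They explain the exponent by compressing each bundle of parallel pairings in a moment expansion to a single line. Every line contributes a factor $(\lambda^2-1)^{-1}$, so the diagrams with the most lines dominate. These are tilings by quadrilaterals, each of weight $v$. We perform this compression for walks in a finite graph. There a further quadrilateral can be inserted at the cost of a factor $1/N$, and it brings two more lines. For walks of length $k$ the expansion parameter is thus $vk^2/N$. By controlling the expansion until this parameter has order $\log N$, we obtain both the size and the sign of the error.

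\begin{theorem}\label{main}
For each $d\ge2$ there are $c,C>0$ such that, for all large $N$, a uniformly random simple $d$-regular digraph on $N$ vertices satisfies
\begin{equation}\label{eq main}
\sqrt d+c\sqrt{\frac{\log N}{N}}\;\le\;|\lambda_2|\;\le\;\sqrt d+C\sqrt{\frac{\log N}{N}}
\end{equation}
with probability at least $1-N^{-c}$. In particular, it is Ramanujan with probability at most $N^{-c}$. The same holds in the configuration model.
\end{theorem}

The proof produces two further results. Let $J$ be the all-ones matrix and put
\[ a=d^{-1/2}\Big(A-\frac dNJ\Big). \]
The spectral radius of $a$ is $\rho=|\lambda_2|/\sqrt d$. An event holds \emph{with high probability} if, for some $c>0$, its probability is at least $1-N^{-c}$ for all large $N$. The first result carries the exponent of Equation \ref{eq HKS} over to finite $N$.

\begin{thmRes}
Fix $\varepsilon>0$. With high probability, $\|(z-a)^{-1}\|\le N^\varepsilon(|z|-1)^{-3/2}$ for all complex $z$ with $N^{-1/2}\log^2N\le|z|-1\le1$.
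\end{thmRes}

The second drives the lower bound in Equation \ref{eq main}, and displays the constant $v$.

\begin{thmTr}
Fix $\varepsilon>0$ and a sufficiently small $\alpha>0$, and put $K=\lceil\alpha\sqrt{N\log N}\,\rceil$. With high probability,
\[ \sum_{1\le k\le\sqrt N}\frac{(\tr a^k)^2}{k^2}\le N^{\varepsilon},\qquad
\sum_{k=K}^{2K}\frac{(\tr a^k)^2}{k^2}\ge N^{v\alpha^2/2-\varepsilon}. \]
\end{thmTr}

Several other ideas are borrowed. Removing tangles from a trace is due to Friedman \cite{Fri}, and the use of centred walk expansions for this purpose to Bordenave \cite{Bor}; the argument of \cite{Cos} follows this line. Those papers treat walks of polylogarithmic length, and we need a different notion of tangle. Summation over diagrams with variable edge lengths is familiar from the Hermitian edge \cite{FS}. The reconnection of a closed walk at its self-intersections comes from periodic orbit theory \cite{SR}, as does the word \emph{encounter}.

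\subsection{Background}
Put $M=dN$ and let $\sigma$ be a uniform permutation of $[N]\times[d]$. A \emph{potential edge} is a tuple $e=(x,i;y,j)$, with tail $x$ and head $y$. Set $X_e=\mathbf 1\{\sigma(x,i)=(y,j)\}$. The \emph{configuration model} is the digraph $G$ formed by the edges with $X_e=1$, and
\begin{equation}\label{eq a}
a(x,y)=d^{-1/2}\sum_{e:\,x\to y}\Big(X_e-\frac1M\Big).
\end{equation}
The probability that $G$ has no loops or multiple edges stays bounded away from $0$ as $N\to\infty$, and on this event $G$ is uniform (cf.\ \cite[Lemma 2.2]{HH}). We therefore work only in the configuration model. A set $S$ of potential edges is \emph{consistent} if no two members share the pair $(x,i)$ or the pair $(y,j)$. Then $\E\prod_{e\in S}X_e=1/(M)_{|S|}$, where $(M)_s=M(M-1)\cdots(M-s+1)$. For other sets this expectation is $0$.

Graphs are directed and may have loops and multiple edges. Walks respect the directions. Connectedness, cycles, trees and degrees refer to the underlying undirected graph, a loop having degree $2$. The \emph{cycle rank} of a connected graph is $|E|-|V|+1$. We write $A_S$ for the adjacency matrix of $S$, and $\tr$ for the unnormalized trace. Throughout, $N$ is large and $C$ denotes a constant depending only on $d$ and on parameters declared fixed. The letter $\Lambda$ denotes a quantity $(\log N)^C$. Both may change from line to line.

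We use three classical results.
\begin{itemize}
\item If $T$ is a tree with in- and out-degrees at most $d$, then
\begin{equation}\label{eq Haagerup}\|A_T^t\|\le(t+1)d^{t/2}.\end{equation}
This is Haagerup's inequality \cite{Haa}, since $T$ embeds in the Cayley digraph of the free group on $d$ generators.
\item For even $\chi\ge2$, the number of fixed-point-free involutions $\pi$ of $\Z/2\chi\Z$ for which $i\mapsto\pi(i+1)$ is a single cycle is
\begin{equation}\label{eq HZ}\frac{(2\chi)!}{2^\chi(\chi+1)!}.\end{equation}
This is the one-vertex case of the Harer--Zagier formula \cite{HZ}.
\item The exterior powers of the standard $(M-1)$-dimensional representation of the symmetric group $S_M$ are irreducible \cite[Proposition 3.12]{FH}.
\end{itemize}

Two standard lemmas complete the background. A \emph{stub} is a directed half-edge attached to one vertex. A graph with stubs is \emph{ordered} if the half-edges at each vertex, stubs included, are linearly ordered. We set $0^0=1$.

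\begin{lemma}\label{lem graphs}
Up to isomorphism, there are at most $C^sg^g$ connected ordered graphs of cycle rank $g$ with $s$ edges and stubs in total.
\end{lemma}

\begin{proof}
Cut in half the $g$ edges outside a spanning tree. Viewing stubs and cut halves as pendant edges, we obtain a plane tree with $s+g\le2s$ edges, of which there are at most $4^{2s}$. There are at most $C^s$ ways to record the directions, the stubs, the cut halves and the first half-edge at each vertex. The cut halves can be rejoined in at most $(2g)^g$ ways.
\end{proof}

\begin{lemma}\label{lem permanent}
Let $B$ be a square matrix. Suppose that each index $x$ occurs $u_x$ times in the list $x_1,\dots,x_P$ and $u'_x$ times in the list $y_1,\dots,y_P$. Then
\[ \Big|\sum_{\pi\in S_P}\prod_{s=1}^PB(x_s,y_{\pi(s)})\Big|\le\|B\|^P\prod_x\sqrt{u_x!\,u'_x!}. \]
\end{lemma}

\begin{proof}
As in \cite{MN}, let $\xi$ and $\eta$ be the projections of $\bigotimes_s\delta_{x_s}$ and $\bigotimes_s\delta_{y_s}$ onto the symmetric tensors. The sum equals $P!\langle\xi,B^{\otimes P}\eta\rangle$, while $\|\xi\|^2=\prod_xu_x!/P!$ and $\|\eta\|^2=\prod_xu'_x!/P!$.
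\end{proof}

\subsection{Organization}
Section \ref{sect tangles} shows that, with high probability, every small subgraph of $G$ has a resolvent of polylogarithmic norm at the critical point $\sqrt d$. Section \ref{sect diagrams} introduces the diagrams and uses this bound to sum them. The outcome is Proposition \ref{prop count}, from which all our moment estimates for walks follow. Section \ref{sect upper} proves the upper bound of Theorem \ref{main}, and Theorem \ref{thm resolvent}. Section \ref{sect lower} proves Theorem \ref{thm traces} and deduces the lower bound.

\section{The Tangle-Free Case}\label{sect tangles}

\subsection{Tangles}
Put
\[ h=\lceil20\log\log N\rceil,\qquad \ell=2h+3,\qquad K_*=\sqrt N\log N. \]
Note that $C^\ell\le\Lambda$. A \emph{thread} of length $s$ in a graph is a sequence $x_0,e_1,x_1,\dots,e_s,x_s$ in which the edges are distinct, $e_t$ joins $x_{t-1}$ and $x_t$ in either direction, and the \emph{inner} vertices $x_1,\dots,x_{s-1}$ have degree $2$.

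\begin{definition}
A \textbf{tangle} is a connected graph with minimum degree at least $2$, with more edges than vertices, and with no thread of length $\ell$. A graph is \textbf{tangle-free} if none of its subgraphs is a tangle. It is \textbf{admissible} if, in addition, its in- and out-degrees are at most $d$.
\end{definition}

This is a variant of path-degeneracy, known from the theory of sparse graphs. Tangles may have large diameter.

\begin{lemma}\label{lem Omega}
Let $\Omega$ be the event that $G$ contains no tangle with at most $K_*$ edges. Then $\P(\Omega^c)\le\Lambda/N$.
\end{lemma}

\begin{proof}
Consider a tangle with $s\le K_*$ edges and $s-\chi$ vertices, so that $1\le\chi\le K_*$. Suppressing the vertices of degree $2$ leaves at most $3\chi$ edges, and hence $s\le3\chi\ell$. The expected number of copies of this tangle in $G$ is at most $N^{s-\chi}d^{2s}/(M)_s\le(2d)^sN^{-\chi}$. By Lemma \ref{lem graphs},
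\[ \P(\Omega^c)\le\sum_{1\le\chi\le K_*}C^{\chi\ell}(\chi+1)^{\chi+1}N^{-\chi}
\le\sum_{1\le\chi\le K_*}\Big(\frac{\Lambda\chi}N\Big)^\chi\le\frac\Lambda N.\qedhere \]
\end{proof}

\subsection{The resolvent of an admissible graph}
Write $\Gamma_S=\sum_{t\ge0}d^{-t/2}A_S^t$.

\begin{proposition}\label{prop Green}
If $S$ is admissible and has at most $N$ vertices, then this series converges and $\|\Gamma_S\|\le C\log^8N$.
\end{proposition}

\begin{proof}
Suppose first that $S=T$ is a tree. By Equation \ref{eq Haagerup}, the terms with $t\le2\log_dN$ have total norm $O(\log^2N)$. There is at most one walk from one vertex to another, so the remaining terms sum to a matrix with entries at most $1/N$. Thus $\|\Gamma_T\|\le C\log^2N$. If $S$ is a tree $T$ with one extra edge $x\to y$, then
\[ \Gamma_S=\Gamma_T+\frac{d^{-1/2}\,\Gamma_T(\cdot,x)\,\Gamma_T(y,\cdot)}{1-d^{-1/2}\Gamma_T(y,x)},\qquad\Gamma_T(y,x)\le1. \]
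Hence $\|\Gamma_F\|\le C\log^4N$ for admissible $F$ with at most $N$ vertices and at most one cycle in each component.

For general $S$, let the \emph{core} of a graph be what remains after repeatedly deleting vertices of degree at most $1$. Start with $S_1=S$. If a component of $S_i$ has more edges than vertices, then its core, not being a tangle, has a thread of length $\ell$. Delete the middle edge $x_i\to y_i$ of this thread to obtain $S_{i+1}$. The process stops at a graph $F$ with at most one cycle in each component.

Let $x_i'$ and $y_i'$ be the inner vertices of the $i$th thread lying $h$ steps outward from $x_i$ and $y_i$. No inner vertex of this thread lies in the core of $S_{i+1}$. Consequently each of the maps $i\mapsto x_i,\,y_i,\,x_i',\,y_i'$ is injective.

A walk between two vertices of a core stays in the core, because a walk cannot cross a bridge in both directions. If $i\le j$, a walk in $F$ from $y_i$ to $x_j$ therefore lies in the core of $S_i$. It avoids the $i$th deleted edge, and $x_j$ is not on the thread between $y_i$ and $y_i'$. Its first $h$ steps must then follow the thread from $y_i$ to $y_i'$. If $i>j$, the same reasoning in $S_j$ shows that its last $h$ steps lead from $x_j'$ to $x_j$. Thus the matrix $Z(i,j)=d^{-1/2}\Gamma_F(y_i,x_j)$ satisfies
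\[ 0\le Z(i,j)\le d^{-h/2}\big(\Gamma_F(y_i',x_j)+\Gamma_F(y_i,x_j')\big). \]
Both matrices on the right are submatrices of $\Gamma_F$, so $\|Z\|\le2d^{-h/2}\|\Gamma_F\|\le\frac12$ by the choice of $h$. Decomposing a walk at its uses of deleted edges gives
\[ \Gamma_S=\Gamma_F+d^{-1/2}\sum_{i,j}\Gamma_F(\cdot,x_i)\Big(\sum_{t\ge0}Z^t\Big)(i,j)\,\Gamma_F(y_j,\cdot). \]
Hence $\|\Gamma_S\|\le\|\Gamma_F\|+2\|\Gamma_F\|^2$.
\end{proof}

\section{The Combinatorics of Long Walks}\label{sect diagrams}

Let $\gamma=(e_1,\dots,e_k)$, $k\ge1$, be a walk made of potential edges. Define
\begin{equation}\label{eq W}
W(\gamma)=d^{-k/2}\sum_{I}\Big(-\frac1M\Big)^{k-|I|}\prod_{t\in I}X_{e_t},
\end{equation}
where $I$ runs over the subsets of $[k]$ for which the graph $\{e_t:t\in I\}$ is tangle-free. We think of $I$ as a \emph{marking}: steps in $I$ are \emph{real} and the others are \emph{jumps}. Let $a^{(k)}(x,y)$ be the sum of $W(\gamma)$ over all walks of length $k$ from $x$ to $y$. On $\Omega$, and for $k\le K_*$, the terms omitted from Equation \ref{eq W} vanish. By Equation \ref{eq a},
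\begin{equation}\label{eq on Omega}
W(\gamma)=d^{-k/2}\prod_{t=1}^k\Big(X_{e_t}-\frac1M\Big),\qquad a^{(k)}=a^k\qquad\text{on }\Omega,\ k\le K_*.
\end{equation}

\subsection{Structure Diagrams}
Fix $q\ge1$. A \emph{family} is a $q$-tuple of walks $(\gamma_1,\dots,\gamma_q)$ of total length at most $K_*$. Let $H=(V,E)$ be the graph of the potential edges it uses. The \emph{multiplicity} of an edge is the total number of its traversals. The \emph{shape} of the family is the isomorphism class of the abstract graph $H$ together with its $q$ walks. A shape has no non-trivial automorphisms, and at most $N^{|V|}d^{2|E|}$ families have a given shape.

A \emph{terminal} is the first or last vertex of one of the walks. A vertex is \emph{ordinary} if it is not a terminal and has in-degree and out-degree $1$ in $H$. All other vertices are \emph{nodes}; a node that is not a terminal has degree at least $3$. The edges of $H$ split into \emph{arcs}, which are directed paths from a node to a node through ordinary vertices. Every walk is a concatenation of whole arcs. An arc has a length $L$ and a multiplicity $m$. It is \emph{single} if $m=1$, a \emph{band} if $m=2$, and \emph{heavy} if $m\ge3$. The two traversals of a band, in order of occurrence in $\gamma_1,\dots,\gamma_q$, are its first and second \emph{lanes}.

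\begin{definition}
Remove all the bands of a shape, leaving a stub at each of their ends. The resulting components are the \textbf{cells}. A cell $\cc$ with $b$ stubs and cycle rank $g$ has \textbf{order} $\omega(\cc)=2-2g-b/2$. If the shape has $R$ bands, its order is the integer
\begin{equation}\label{eq order}
\omega=\sum_\cc\omega(\cc)=R+2(|V|-|E|).
\end{equation}
Its \textbf{rank} $\rk$ is the rank of the $q\times R$ matrix recording how often each walk traverses each band.
\end{definition}

A cell without terminals is an \emph{encounter} if it has one of two forms. It is either one node with two incoming and two outgoing stubs, or one arc of multiplicity $4$ with two incoming stubs at its tail and two outgoing stubs at its head.

\begin{lemma}\label{lem cells}
\textup{(i)} A cell without terminals is either an encounter, of order $0$, or has order at most $-1$.

\textup{(ii)} If all the walks are closed, then a cell of positive order has order $1$ and consists of one terminal with two stubs.
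\end{lemma}

\begin{proof}
In both cases the multiplicities form a flow that is conserved at each node of the cell. So half of the stubs are incoming, and the order is an integer. If $b=0$, the cell contains a whole walk. This is impossible in (i), and forces $g\ge1$ in (ii).

Suppose $g=0$. Each arc disconnects the cell, and its multiplicity is twice the excess of incoming over outgoing stubs on the side of its tail. This multiplicity is not $2$, so it is at least $4$. If $b=2$, there are therefore no arcs, and the cell is a node of degree $2$, which must be a terminal. This proves (ii). In (i), the only remaining case of non-negative order is $g=0$, $b=4$. All nodes then have degree at least $3$, so there is at most one arc, and the cell is an encounter.
\end{proof}

\begin{remark}
The cells and the bands joining them form a diagram dual to a partition structure diagram of \cite{HKS}. Bands correspond to labelled $2$-gons, and encounters to quadrilateral tiles. A tree with $2p$ terminal leaves and $p-1$ encounters has $3p-2$ bands, the number of lines in a tiling of a $2p$-gon by quadrilaterals.
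\end{remark}

\subsection{The weight of a cell}
Given a cell $\cc$, declare each step along a heavy arc of $\cc$ to be a jump with probability $N^{-2/3}/(1+N^{-2/3})$, independently. Let $P_\cc$ be the probability that, for every $j$, the heavy edges of $\cc$ on which $\gamma_j$ makes a real step form an admissible graph. Set
\begin{equation}\label{eq w}
w(\cc)=P_\cc\prod_{\text{single arcs}}(4d)^\ell2^{-L}\prod_{\text{heavy arcs}}d^{L(1-m/2)}.
\end{equation}

\begin{lemma}\label{lem shape}
For any shape of total length at most $n\le K_*$, the sum over the families of that shape satisfies
\[ \sum\Big|\E\prod_{j=1}^qW(\gamma_j)\Big|\le Ce^{Cn^2/N}N^{|V|-|E|}\prod_\cc w(\cc). \]
\end{lemma}

\begin{proof}
Expand by Equation \ref{eq W}. A marking of the family contributes only if the real edges of each walk are tangle-free and the set of all real edges is consistent.

Call an edge \emph{free} if it lies in a single arc of length at least $\ell$, and is neither the first nor the last edge of that arc. No other edge of $H$ has the same tail or the same head as a free edge. Moreover, no tangle in $H$ contains a free edge, since it would contain the whole arc and hence a thread of length $\ell$. Thus neither condition depends on the marks of the free edges.

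Let there be $f$ free edges. Fix the marks of all other steps, and let $s$ be the number of distinct real edges among them. If $\Theta$ is a sum of $M+1$ independent standard exponential variables, then $1/(M)_s=\E\Theta^{-s}$. The sum over the marks of the free edges is therefore
\[ \sum_{i=0}^f\binom fi\frac{(-1/M)^{f-i}}{(M)_{s+i}}
=M^{-s-f}\,\E\Big[\Big(\frac M\Theta\Big)^{s+f}\Big(1-\frac\Theta M\Big)^f\Big]. \]
We have $\E(M/\Theta)^{2(s+f)}\le M^{2n}/(M)_{2n}\le e^{4n^2/M}$. For $f\ge1$, Bernstein's inequality gives $\|1-\Theta/M\|_{L^{2f}}\le C\sqrt{f/M}\le1/(2d)$. By Cauchy--Schwarz, the displayed sum has modulus at most $e^{2n^2/M}M^{-s-f}(2d)^{-f}$.

Now extract a factor $M^{-|E|}$. A non-free edge of multiplicity $m$ carrying $i$ jumps is left with the factor $M^{-i}$ if $i<m$, and $M^{1-m}$ if $i=m$. This factor equals $1$ if $m=1$, is at most $N^{-i/2}$ if $m=2$, and is at most $N^{-2i/3}$ if $m\ge3$. A contributing marking satisfies the condition defining $P_\cc$ in every cell. So the sum of these factors over contributing markings is at most
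\[ 2^{\#\{\text{non-free single edges}\}}\,(1+N^{-1/2})^n\prod_\cc P_\cc, \]
and $(1+N^{-1/2})^n\le e^{1+n^2/N}$.

Finally, the number of families, the factor $M^{-|E|}$ and the normalization in Equation \ref{eq W} together give at most $N^{|V|-|E|}\prod_{e}d^{1-m(e)/2}$. Bands contribute $1$ to this product. A single arc has collected $(2\sqrt d)^L$ if $L<\ell$, and $4d^{L/2}(2d)^{2-L}$ otherwise. Both are at most $(4d)^\ell2^{-L}$.
\end{proof}

An \emph{ordered shape} is a shape with a linear order on the half-edges at each node. A \emph{passage} through a cell is a maximal portion of a walk inside that cell. It begins at an incoming lane or at the start of the walk, follows a possibly empty sequence of arcs, and ends at an outgoing lane or at the end of the walk. It carries the index $j$ of its walk.

The \emph{type} of a cell in an ordered shape is the isomorphism class of the following data: its ordered graph of nodes, arcs and stubs, the lengths of its arcs, and its passages. The type determines $w(\cc)$. Put
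\[ \bar w(\cc)=w(\cc)\Big/\prod_{\text{nodes }x\text{ of }\cc}\deg(x)!, \]
where degrees include stubs. An encounter whose arc has length $L\ge0$ has $w\le d^{-L}$, and there are boundedly many types for each $L$. Hence
\begin{equation}\label{eq encounters}
\sum_{\text{encounter types}}\bar w\le C.
\end{equation}
For all other cells we can afford logarithmic losses.

\begin{lemma}\label{lem types}
The sum of $\bar w$ over all types with $b$ stubs and cycle rank $g$ is at most $\Lambda^{b+g+1}g^g$.
\end{lemma}

\begin{proof}
Let the cell have $\nu_0$ nodes and $\nu_1=\nu_0-1+g$ arcs. At most $2q$ nodes are terminals, so $2\nu_1+b\ge3\nu_0-4q$ and thus $\nu_1\le b+3g+4q$. By Lemma \ref{lem graphs}, there are at most $C^{b+g+1}g^g$ ways to choose the ordered graph, the nodes at which walks start and end, the set of single arcs, and the index $j$ of each lane and each single arc. Fix these data. Fix also the lengths of the arcs, whose sum is at most $K_*$.

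Cut the passages at the single arcs. This leaves \emph{runs}, which are possibly empty walks along heavy arcs. A run starts at a \emph{source}: an incoming lane, the head of a single arc, or the start of a walk. It ends at a \emph{sink}: an outgoing lane, the tail of a single arc, or the end of a walk. The sources and sinks, with their indices, are already fixed. It remains to sum, for each $j$, over the bijections from the sources to the sinks of index $j$, and over the runs joining them.

For a marking counted by $P_\cc$, let $S_j$ be the set of heavy arcs that $\gamma_j$ traverses at least once without a jump. The union of the arcs in $S_j$ is admissible. Every traversal by $\gamma_j$ of another heavy arc contains a jump, an event of probability at most $LN^{-2/3}$. Therefore
\[ P_\cc\le\sum_{S_1,\dots,S_q}\ \prod_j\ \prod_{\substack{\text{traversals by }\gamma_j\text{ of}\\ \text{heavy arcs outside }S_j}}LN^{-2/3}, \]
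where each $S_j$ ranges over the sets of heavy arcs with admissible union. There are at most $2^{q\nu_1}$ terms, and we fix one.

Write $L'=\min(L,\ell)$. For $m\ge3$ we have $m/2-1\ge1/4+m/12$, and so
\begin{equation}\label{eq split}
d^{L(1-m/2)}\le d^{2\ell-L/4}\,\big(d^{-L'/2-(L-L')/12}\big)^m.
\end{equation}
Set aside the factor $d^{2\ell-L/4}$, and give one copy of the factor in parentheses to each traversal. A traversal by $\gamma_j$ then has weight at most $d^{-L'/2}$ if the arc is in $S_j$, and at most $Ld^{-L/12}N^{-2/3}\le CN^{-2/3}$ otherwise. Let $B_j'$ and $B_j''$ be the adjacency matrices on the nodes given by these two kinds of arcs, with these upper bounds as weights.

Form a graph $S$ from all the nodes and the arcs of $S_j$, each shortened to length $L'$. A tangle in $S$ cannot use an arc of length $\ell$, so $S$ is still admissible. The matrix $\sum_t(B_j')^t$ is a submatrix of $\Gamma_S$, and so has norm at most $C\log^8N$ by Proposition \ref{prop Green}. Also $\|B_j''\|\le CK_*N^{-2/3}\le N^{-1/7}$. A Neumann series now shows that $B_j=\sum_t(B_j'+B_j'')^t$ has norm at most $\Lambda$.

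The entry $B_j(x,y)$ bounds the total weight of the runs of index $j$ from $x$ to $y$. Apply Lemma \ref{lem permanent} to each $B_j$. There are at most $2b+\nu_1+q$ sources, and at most $2\deg(x)+2q$ sources and sinks at the node $x$. The sum over all systems of runs is thus at most
\[ \Lambda^{2b+\nu_1+q}\prod_x\sqrt{(2\deg(x)+2q)!}\le\Lambda^{b+g+1}\prod_x\deg(x)!. \]
The factorials cancel those in $\bar w$. Last, summing $(4d)^\ell2^{-L}$ or $d^{2\ell-L/4}$ over $L$ costs a factor $\Lambda$ for each arc.
\end{proof}

\subsection{Summing over shapes}
Put $\kappa_0=e^{\sqrt{\log N}}$. This is $N^{o(1)}$, but it exceeds every fixed power of $\log N$.

\begin{proposition}\label{prop count}
Fix $q\ge1$, $\nu\in\{0,1\}$ and an integer $\theta\ge0$. Let $\kappa_0\le\kappa\le\sqrt N$ and $\kappa\le n\le\kappa\log N$. Let $\mathscr S$ be a set of shapes of total length at most $n$ with $|V|-|E|\le\nu$. Suppose that either
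\begin{enumerate}
\item[(a)] $\omega\le\theta$ throughout $\mathscr S$, or
\item[(b)] the lengths of $\gamma_1,\dots,\gamma_q$ are prescribed, and $\omega-\rk\le\theta$ throughout $\mathscr S$.
\end{enumerate}
Then the sum over all families with shape in $\mathscr S$ satisfies
\[ \sum\Big|\E\prod_{j=1}^qW(\gamma_j)\Big|\le\Lambda\,e^{Cn^2/\kappa^2}\Big(\frac N{\kappa^2}\Big)^{\nu}\kappa^\theta. \]
\end{proposition}

\begin{proof}
By Equation \ref{eq order}, $N^{|V|-|E|}\le(N/\kappa^2)^\nu\kappa^{\omega-R}$. In view of Lemma \ref{lem shape}, it is enough to bound $\sum_{\mathscr S}\kappa^{\omega-R}\prod_\cc w(\cc)$ by $\Lambda e^{Cn^2/\kappa^2}\kappa^\theta$. Fix the value of $\omega$, which lies in $[-2n,4q]$. In case (b) fix also the value $r\le q$ of the rank. In case (a) put $r=0$.

A shape with $t$ cells can be ordered, and its cells numbered, in exactly $t!\prod_x\deg(x)!$ ways, the product being over its nodes. The result is determined by the list of cell types, a bijection from outgoing to incoming stubs, and the band lengths. There are at most $R!$ bijections. The band lengths are positive integers with sum at most $n$. In case (b), once the types and the bijection are given, they satisfy a linear system of rank $r$, so some $R-r$ of them determine the rest. In both cases there are at most $n^{R-r}/(R-r)!$ choices. Put $\tau=2n/\kappa$, and note that $R!/(R-r)!\le C2^R$ and $n\ge\kappa$. The part of the sum under consideration is then at most
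\begin{equation}\label{eq lists}
C\kappa^{\omega-r}\sum_{t\ge1}\frac1{t!}\sum_{\cc_1,\dots,\cc_t}\ \prod_{i=1}^t\tau^{b(\cc_i)/2}\,\bar w(\cc_i),
\end{equation}
where the inner sum is over the lists of types arising from shapes of order $\omega$.

Call a cell \emph{exceptional} if it is not an encounter. The orders of the exceptional cells sum to $\omega$. At most $2q$ of them contain terminals, and these have order at most $2$. The others have order at most $-1$ by Lemma \ref{lem cells}. So there are at most $|\omega|+6q$ exceptional cells. For every cell, $b+g+1\le5-2\omega(\cc)$ and $g-1\le-\omega(\cc)/2$. Summing over the exceptional cells gives
\[ \sum(b+g+1)\le C(|\omega|+1),\qquad\sum(g-1)_+\le|\omega|/2+2q. \]
Since $g^g\le2^gg^{g-1}$ for $g\ge1$, it follows that $\prod g^g\le C^{|\omega|+1}(|\omega|+1)^{|\omega|/2}$.

Fix the positions and the parameters $(b,g)$ of the exceptional cells in the list. By Lemma \ref{lem types} and $\tau\le2\log N$, the sum over their types is at most
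\[ \prod\Lambda^{b+g+1}g^g\le\Lambda^{|\omega|+1}(|\omega|+1)^{|\omega|/2}\prod2^{-b-g}. \]
Now $\sum_{b,g}2^{-b-g}=4$, and each encounter contributes at most $C\tau^2$ by Equation \ref{eq encounters}. So the expression in Equation \ref{eq lists} is at most
\[ \Lambda^{|\omega|+1}(|\omega|+1)^{|\omega|/2}\,\kappa^{\omega-r}\,e^{4+C\tau^2}. \]
There are boundedly many terms with $\omega\ge0$, and in each of them $\omega-r\le\theta$. For $\omega<0$ we use $|\omega|\le2\kappa\log N$, which gives $\Lambda\sqrt{|\omega|+1}\le\kappa^{2/3}$. These terms sum to at most $\Lambda e^{C\tau^2}\sum_{\omega<0}\kappa^{\omega/3}\le\Lambda e^{C\tau^2}$.
\end{proof}

\section{Resolvents and the Upper Bound}\label{sect upper}

\subsection{Moments}
The exponent $3p-2$ below is the one found in \cite{HKS} for the moments of $|\lambda-a_\infty|^{-2}$.

\begin{proposition}\label{prop moments}
Fix an integer $p\ge1$. Let $\kappa_0\le\kappa\le\sqrt N$ and $1\le k\le2\kappa\sqrt{\log N}$. If $Y=\sum_{j=1}^kc_ja^{(j)}$ with deterministic $|c_j|\le1$, then
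\[ \E\|Y\|^{2p}\le\E\tr(YY^*)^p\le\Lambda\,e^{Ck^2/\kappa^2}N\kappa^{3p-2}. \]
\end{proposition}

\begin{proof}
The trace is a sum over families of $2p$ walks, with coefficients of modulus at most $1$. Cyclically consecutive walks share their last and first vertices alternately. So $H$ is connected, $|V|-|E|\le1$, and there are at most $2p$ terminals. If there are no bands, then $\omega\le2$. Otherwise every cell has a stub, and hence order at most $3/2$. By Lemma \ref{lem cells}(i), $\omega\le3p$ in either case. Apply Proposition \ref{prop count}(a) with $\nu=1$ and $n=2p\max(k,\kappa)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Take $p=1$, $\kappa=\sqrt N$, $k=\lceil\sqrt{N\log N}\,\rceil$ and $Y=a^{(k)}$. Then $\E\|a^{(k)}\|^2\le N^{C}$. By Markov's inequality, Lemma \ref{lem Omega} and Equation \ref{eq on Omega}, we have $\rho^{2k}\le\|a^k\|^2\le N^{C+1}$ with probability at least $1-\Lambda/N$. Taking roots gives $\rho\le1+C\sqrt{(\log N)/N}$.
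\end{proof}

\subsection{The resolvent near the edge}

\begin{theorem}\label{thm resolvent}
Fix $\varepsilon>0$. With high probability, $\|(z-a)^{-1}\|\le N^\varepsilon(|z|-1)^{-3/2}$ for all complex $z$ with $N^{-1/2}\log^2N\le|z|-1\le1$.
\end{theorem}

\begin{proof}
We may assume $\varepsilon\le\frac12$. For $k\le\sqrt N$, use Proposition \ref{prop moments} with $\kappa=\max(k,\kappa_0)$ and $p=\lceil10/\varepsilon\rceil$. It gives $\P(\|Y\|>N^{\varepsilon/2}k^{3/2})\le N^{-8}$. Apply this to $a^{(k)}$ and to $Y_k(z)=\sum_{j=1}^kz^{-j}a^{(j)}$, for every $k\le\sqrt N$ and every $z$ in an $N^{-3}$-net of $\{1\le|z|\le2\}$ with $O(N^6)$ points. With high probability all these bounds hold and $\Omega$ occurs. The Lipschitz constant of $Y_k$ on the annulus is then at most $\sum_{j\le k}j\|a^j\|\le N^2$. So $\|Y_k(z)\|\le1+N^{\varepsilon/2}k^{3/2}$ on the whole annulus.

Given $z$ as in the statement, take $k=\lfloor(|z|-1)^{-1}\log^2N\rfloor\le\sqrt N$. Then $\|(a/z)^{k+1}\|\le\sqrt d\,Ne^{-(\log^2N)/2}\le\frac12$. The identity $(1-a/z)(1+Y_k(z))=1-(a/z)^{k+1}$ yields $\|(z-a)^{-1}\|\le2(2+N^{\varepsilon/2}k^{3/2})$, which implies the claim.
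\end{proof}

\section{Traces and the Lower Bound}\label{sect lower}

\subsection{Balanced Pairs}
Two closed walks are \emph{balanced} if they traverse every edge equally often; in particular they have the same length. Put
\[ T_k=\tr a^{(k)},\qquad Q_k=\sum_{(\gamma,\gamma')\text{ balanced}}W(\gamma)W(\gamma'),\qquad D_k=T_k^2-Q_k, \]
where the sum is over closed walks of length $k$. We show that $D_k$ is negligible on average and that $Q_k$ is large.

\begin{lemma}\label{lem closed}
A shape of $q$ closed walks has $|V|\le|E|$ and $\omega-\rk\le q/2$. If $\omega-\rk=q/2$, then the walks can be grouped into balanced pairs.
\end{lemma}

\begin{proof}
Every vertex has an outgoing edge, so $|V|\le|E|$. Suppose that $q'$ of the walks use a band. Each other walk lies in a cell with $g\ge1$, so Lemma \ref{lem cells}(ii) gives $\omega\le q'$. The matrix defining the rank has $q'$ non-zero rows, and its columns are non-negative integer vectors with sum $2$. The supports of a basis of columns cover all non-zero rows, so $\rk\ge q'/2$. Hence $\omega-\rk\le q'/2\le q/2$.

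Equality forces $q'=q$, $\omega=q$ and $\rk=q/2$. The supports of a basis then partition $[q]$ into pairs. Every column is constant on each pair, so paired walks traverse each band equally often. Since $\omega=q$, Lemma \ref{lem cells} shows that every cell is a single terminal or an encounter. The number of times a walk traverses the arc of an encounter is the sum of the corresponding numbers for the two incoming bands. So paired walks are balanced.
\end{proof}

\begin{lemma}\label{lem Q}
Fix $\alpha>0$ and put $K=\lceil\alpha\sqrt{N\log N}\,\rceil$. With high probability,
\[ Q_k\ge\Lambda^{-1}k\,e^{vk^2/(2N)}\qquad\text{for all }K\le k\le2K. \]
\end{lemma}

\begin{proof}
Let $t_0=\lceil\log^3N\rceil$. By Proposition \ref{prop moments} with $p=1$ and $\kappa=\sqrt N$, with high probability $\Omega$ occurs and $\|a^{t_0}\|\le N^2$. We work on this event. Since $d^{-t}A^t-J/N=(a/\sqrt d)^t$ and $\|a/\sqrt d\|\le1$, we have
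\begin{equation}\label{eq mixing}
A^t(x,y)=\frac{d^t}N\big(1+O(1/N)\big)\qquad\text{for all }t\ge t_0\text{ and all }x,y.
\end{equation}
By Equation \ref{eq on Omega}, every term of $Q_k$ is a square. A balanced pair of walks lying in $G$ contributes $d^{-k}(1-1/M)^{2k}=(1-o(1))d^{-k}$. It therefore suffices to construct many such pairs.

Put $\mu=vk^2/(2N)$ and $\chi=2\lfloor\mu/2\rfloor$; both have order $\log N$. Choose times $s_1<\cdots<s_{2\chi}$ in $[k]$ whose cyclic gaps all exceed $t_0$. As $\chi^2t_0=o(k)$, there are $(1-o(1))k^{2\chi}/(2\chi)!$ choices. Choose also one of the involutions $\pi$ counted in Equation \ref{eq HZ}. Call a closed walk $\gamma=(e_t)_{t\in\Z/k\Z}$ in $G$ \emph{compatible} if, for each $i$, the edges $e_{s_i}$ and $e_{s_{\pi(i)}}$ are distinct and have the same tail. Choosing these edges first and filling the gaps by Equation \ref{eq mixing}, we find that the number of compatible walks is
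\begin{equation}\label{eq compatible}
(1+o(1))\,\big(Nd(d-1)\big)^\chi\,\frac{d^{k-2\chi}}{N^{2\chi}}=(1+o(1))\,d^k\Big(\frac vN\Big)^\chi.
\end{equation}

Discard the walks in which two different cyclic positions begin the same string of $t_0$ edges. A walk in $G$ is determined by its first vertex and its word of outgoing labels in $[d]^k$. A repetition at two given positions determines $t_0$ letters from the others. So at most $Nk^2d^{k-t_0}$ walks are discarded. This is negligible in Equation \ref{eq compatible}, because $(v/N)^\chi\ge e^{-C\log^2N}$.

Cut a remaining walk into the segments $(e_{s_i},\dots,e_{s_{i+1}-1})$, $i\in\Z/2\chi\Z$. Segment $i$ ends at the vertex where segment $\pi(i+1)$ begins. Since $i\mapsto\pi(i+1)$ is one cycle, joining the segments in this order gives one closed walk $\gamma'$, balanced with $\gamma$. Its first step can be chosen in $k$ ways. Thus $\gamma'_t=e_{\phi(t)}$ for a bijection $\phi$ of $\Z/k\Z$, which has $\phi(t+1)=\phi(t)+1$ except at $2\chi$ \emph{switches}. The map $\phi$ determines the times $s_i$, the involution $\pi$ and the first step.

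We claim that $(\gamma,\gamma')$ determines $\phi$. Suppose that $\tilde\phi$ gives the same pair. There is a string of $t_0$ consecutive times within which neither map switches. Strings of length $t_0$ in $\gamma$ are distinct, so $\phi=\tilde\phi$ there. Now suppose $\phi(t)=\tilde\phi(t)$. Each map switches after time $t$ exactly when $\gamma'_{t+1}\ne e_{\phi(t)+1}$. If neither switches, they agree at $t+1$. If both do, they then follow $\gamma$ for $t_0$ steps, and again agree at $t+1$. This proves the claim.

The number of balanced pairs in $G$ is therefore at least
\[ (1-o(1))\,k\cdot\frac{k^{2\chi}}{(2\chi)!}\cdot\frac{(2\chi)!}{2^\chi(\chi+1)!}\cdot d^k\Big(\frac vN\Big)^\chi
=(1-o(1))\,k\,d^k\frac{\mu^\chi}{(\chi+1)!}. \]
By Stirling's formula, $\mu^\chi/(\chi+1)!\ge e^\mu/\Lambda$.
\end{proof}

\begin{theorem}\label{thm traces}
Fix $\varepsilon>0$ and a sufficiently small $\alpha>0$, and put $K=\lceil\alpha\sqrt{N\log N}\,\rceil$. With high probability,
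\[ \sum_{1\le k\le\sqrt N}\frac{(\tr a^k)^2}{k^2}\le N^{\varepsilon},\qquad
\sum_{k=K}^{2K}\frac{(\tr a^k)^2}{k^2}\ge N^{v\alpha^2/2-\varepsilon}. \]
The permitted range of $\alpha$ depends only on $d$.
\end{theorem}

\begin{proof}
On $\Omega$ we may replace $\tr a^k$ by $T_k$. For $k\le\sqrt N$, apply Proposition \ref{prop count}(b) with $q=2$, $\nu=0$, $\kappa=\max(k,\kappa_0)$ and $n=2\kappa$. Lemma \ref{lem closed} allows $\theta=1$, so $\E T_k^2\le\Lambda\kappa_0k$. Thus $\E\sum_{k\le\sqrt N}T_k^2/k^2\le N^{o(1)}$, and Markov's inequality gives the first bound.

For $K\le k,k'\le2K$, the product $D_kD_{k'}$ is a sum over families of four closed walks, of lengths $k,k,k',k'$, in which neither $(\gamma_1,\gamma_2)$ nor $(\gamma_3,\gamma_4)$ is balanced. If $k\ne k'$, no other pair can be balanced either. Lemma \ref{lem closed} then gives $\omega-\rk\le1$. If $k=k'$, it gives $\omega-\rk\le2$. Apply Proposition \ref{prop count}(b) with $q=4$, $\nu=0$, $\kappa=\sqrt N$ and $n=8K$. If $\alpha$ is small enough in terms of $d$, the exponential factor is at most $N^{1/4}$, and
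\[ \E\Big(\sum_{k=K}^{2K}D_k\Big)^2\le\Lambda N^{1/4}\big(K^2\sqrt N+KN\big)\le\Lambda N^{7/4}. \]
Hence $|\sum_kD_k|\le N$ with high probability. By Lemma \ref{lem Q}, $\sum_kQ_k\ge K^2N^{v\alpha^2/2}/\Lambda$ with high probability, and this is much larger than $N$. Since $T_k^2=Q_k+D_k$, the second bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
To pass from traces to eigenvalues we use the reversed characteristic polynomial $f(z)=\det(1-za)=\sum_{j=0}^{N-1}f_jz^j$. Second moments of such coefficients were used for upper bounds on the spectral radius in \cite{BCG,CLZ}. The use of exterior powers below follows \cite{HPS}.

\begin{lemma}\label{lem det}
With probability at least $1-1/N$, we have $|f(z)|\le N^2$ for all $|z|\le1$.
\end{lemma}

\begin{proof}
Let $U_\sigma$ be the permutation matrix of $\sigma$, restricted to the functions on $[N]\times[d]$ with sum zero. Let $\Pi$ be the orthogonal projection of this space onto the functions of the first coordinate; it has rank $N-1$. The matrix $a$ vanishes on the constants, and on their orthogonal complement it is unitarily equivalent to the compression of $\sqrt d\,U_\sigma$ by $\Pi$. Hence $f_j=(-\sqrt d)^j\tr\big((\wedge^j\Pi)(\wedge^jU_\sigma)\big)$. By irreducibility and Schur orthogonality,
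\[ \E f_j^2=d^j\binom{N-1}j\Big/\binom{M-1}j=\prod_{i=1}^j\frac{d(N-i)}{dN-i}\le1. \]
Thus $\E\sum_j|f_j|\le N$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Fix $\alpha$ and $K$ as in Theorem \ref{thm traces}, and put $\beta=v\alpha^2/2$. Work on the event that Lemma \ref{lem det} and Theorem \ref{thm traces} both apply, the latter with $\varepsilon=\beta/8$.

Let $r>\max(1,\rho)$. Then $f$ has no zeros in $|z|\le1/r$, and
\[ u(x)=2\log N-\log|f(e^{ix}/r)|=2\log N+\sum_{k\ge1}\frac{\tr a^k}{k\,r^k}\cos kx \]
is a non-negative function. Its Fourier coefficients are $\hat u(0)=2\log N$ and $\hat u(\pm k)=\tr a^k/(2kr^k)$.

By an argument of Wiener (cf.\ \cite[Chapter 7]{Mon}), positivity prevents the high frequencies of $u$ from carrying much more mass than the low ones. Let $K_0=\lfloor\sqrt N\rfloor$, and let $\Phi(x)=\sum_k(1-|k|/K_0)_+e^{ikx}\ge0$ be the Fej\'er kernel. The function $\Psi(x)=\sum_k|\hat u(k)|^2e^{ikx}$ is the autocorrelation of $u$, so it is non-negative. For every integer $m$,
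\[ \sum_k\Big(1-\frac{|k-m|}{K_0}\Big)_+|\hat u(k)|^2=\int_0^{2\pi}\Psi\Phi\,e^{-imx}\frac{dx}{2\pi}
\le\int_0^{2\pi}\Psi\Phi\,\frac{dx}{2\pi}\le\sum_{|k|<K_0}|\hat u(k)|^2. \]
Sum over the multiples $m$ of $K_0$ in $[0,2K+K_0]$. There are at most $\Lambda$ of them, and the weights on the left add up to $1$ for $0\le k\le2K$. We obtain
\[ r^{-4K}\sum_{k=K}^{2K}\frac{(\tr a^k)^2}{k^2}\le\Lambda\Big(1+\sum_{1\le k\le\sqrt N}\frac{(\tr a^k)^2}{k^2}\Big). \]
Theorem \ref{thm traces} now gives $r^{4K}\ge N^{\beta/2}$. Letting $r\downarrow\max(1,\rho)$, we conclude that $\rho>1$ and
\[ \rho\ge N^{\beta/(8K)}\ge1+\frac{\beta\log N}{8K}\ge1+c\sqrt{\frac{\log N}N}. \]
Since $|\lambda_2|=\sqrt d\,\rho$, this and the upper bound of Section \ref{sect upper} prove Theorem \ref{main}.
\end{proof}

\begin{remark}
The proof does not identify the constant in Equation \ref{eq main}. Lemma \ref{lem Q} suggests that the edge of $a$ resembles that of a Ginibre matrix of size $N/v$. This would give $|\lambda_2|-\sqrt d\sim\sqrt{(d-1)(\log N)/(4N)}$, with Gumbel fluctuations at a lower order. We leave this as a conjecture.
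\end{remark}

\begin{thebibliography}{99}
\bibitem{Bor} C. Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BCG} C. Bordenave, D. Chafa\"i and D. Garc\'ia-Zelada, \emph{Convergence of the spectral radius of a random matrix through its characteristic polynomial}, Probab. Theory Related Fields 182 (2022).
\bibitem{BZ} C. Bordenave and Y. Zhu, \emph{A second eigenvalue lower bound for the directed configuration model}, arXiv:2611.07104.
\bibitem{CEX} G. Cipolloni, L. Erd\H{o}s and Y. Xu, \emph{Universality of extremal eigenvalues of large random matrices}, arXiv:2312.08325.
\bibitem{Cos} S. Coste, \emph{The spectral gap of sparse random digraphs}, Ann. Inst. Henri Poincar\'e Probab. Stat. 57 (2021).
\bibitem{CLZ} S. Coste, G. Lambert and Y. Zhu, \emph{The characteristic polynomial of sums of random permutations and regular digraphs}, arXiv:2204.00524.
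\bibitem{CZ} S. Coste and Y. Zhu, \emph{The spectral edge of sparse directed Erd\H{o}s--R\'enyi graphs}, arXiv:2609.18369.
\bibitem{FS} O. Feldheim and S. Sodin, \emph{A universality result for the smallest eigenvalues of certain sample covariance matrices}, Geom. Funct. Anal. 20 (2010).
\bibitem{Fri} J. Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008).
\bibitem{FH} W. Fulton and J. Harris, \emph{Representation Theory: A First Course}, Springer, 1991.
\bibitem{Haa} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).
\bibitem{HKS} U. Haagerup, T. Kemp and R. Speicher, \emph{Resolvents of $\mathscr R$-diagonal operators}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{HPS} C. Hall, D. Puder and W. Sawin, \emph{Ramanujan coverings of graphs}, Adv. Math. 323 (2018).
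\bibitem{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).
\bibitem{HH} Y. He and J. Huang, \emph{The oriented Kesten--McKay law for random regular digraphs}, arXiv:2609.05297.
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau, \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263.
\bibitem{MN} M. Marcus and M. Newman, \emph{Inequalities for the permanent function}, Ann. of Math. 75 (1962).
\bibitem{Mon} H. L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, Amer. Math. Soc., 1994.
\bibitem{Par} O. Parzanchevski, \emph{Ramanujan graphs and digraphs}, in: Analysis and Geometry on Graphs and Manifolds, Cambridge Univ. Press, 2020, 344--367.
\bibitem{Rid} B. Rider, \emph{A limit theorem at the edge of a non-Hermitian random matrix ensemble}, J. Phys. A 36 (2003).
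\bibitem{SR} M. Sieber and K. Richter, \emph{Correlations between periodic orbits and their r\^ole in spectral statistics}, Phys. Scripta T90 (2001).
\end{thebibliography}

\end{document}
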